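\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\CP}{{\mathbb C}{\mathbb P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title{Plane fields on complex projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A field of $r$-planes on a manifold is a real subbundle of rank $r$ of its tangent bundle. Glover, Homer and Stong found the ranks of the complex subbundles of the tangent bundle of $\CP^n$. We solve the real problem: for $1 \le r \le n$, there is a field of $r$-planes on $\CP^n$ if and only if $r = 2k$ is even and $n+1$ is divisible by an explicit integer $M_k$. The sequence $M_k$ begins $2, 48, 48, 11520, 23040$. This determines the signatures of pseudo-Riemannian metrics on $\CP^n$.
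\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed manifold. A \emph{field of $r$-planes} on $X$ is a continuous real subbundle of rank $r$ of the tangent bundle of $X$. The plane field problem asks for which $r$ such a field exists; see the survey~\cite{thomas}. Passing to the orthogonal complement, one may assume that $2r \le \dim X$. We will be concerned with $X = \CP^n$. We write $T$ for its tangent bundle and $H$ for the hyperplane line bundle.

\begin{example} \label{ex1}
If $n$ is odd, then $\CP^n$ fibers over a quaternionic projective space, with projective lines as fibers. The tangent planes to the fibers form a field of $2$-planes, isomorphic to $H^2$.
\qed
\end{example}

\begin{example} \label{ex2}
Suppose $T = E \oplus F$, where $E$ has rank $1 \le r \le n$. The product of the Euler classes of $E$ and $F$ is non-zero, so $r$ is even. Moreover, $E$ lifts to a field of $r$-planes on $S^{2n+1}$. By theorems of Steenrod~\cite[\S 27]{steenrod} and Adams~\cite{adams}, $r$ is therefore less than the Radon--Hurwitz number of $2n+2$. In particular, $n$ is odd.
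\qed
\end{example}

These examples settle the cases where $n$ is even, $r$ is odd, or $r = 2$. To describe the general case, let $\nu_p$ be the $p$-adic valuation, put $\nu = \nu_2$, and set
\[ d_m = 2^{2m + \nu((2m)!)} \prod_{p \text{ odd prime}} p^{\lfloor 2m/(p-1) \rfloor} . \]
The numbers $d_m = 1, 24, 5760, 967680, \dots$ are familiar as the denominators of the $\hat{A}$-polynomials. For $k \ge 1$ and $m = \lfloor k/2 \rfloor$, define
\[ M_k = \begin{cases} 4 d_m & \text{if $k \equiv 1 \pmod 4$ and $k > 1$,} \\ 2 d_m & \text{otherwise.} \end{cases} \]
The first few values are as follows.
\[ \begin{array}{c|cccccc}
2k & 2 & 4, \, 6 & 8 & 10 & 12, \, 14 & 16 \\ \hline
M_k & 2 & 48 & 11520 & 23040 & 1935360 & 928972800
\end{array} \]

\begin{thm} \label{thm.main}
(a) If $\CP^n$ has a field of $r$-planes and $1 \le r \le n$, then $r = 2k$ is even and $M_k$ divides $n+1$.

\smallskip
(b) Conversely, if $M_k$ divides $n+1$, then $\CP^n$ has a field of $2k$-planes. It can be chosen isomorphic, as a real bundle, to the sum of $k$ copies of $H^2$.
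\end{thm}

For instance, $\CP^{47}$ is the first complex projective space whose tangent bundle is a sum of two real bundles of rank greater than $2$.

\begin{cor} \label{cor.main}
(a) For $1 \le r \le n$, there is a pseudo-Riemannian metric of signature $(r, 2n-r)$ on $\CP^n$ if and only if $r$ is even and $M_{r/2}$ divides $n+1$.

\smallskip
(b) Let $r(n)$ be the largest $r \le n$ such that $\CP^n$ has a field of $r$-planes. Then
\[ \limsup_{n \to \infty} \; r(n) \, \frac{\log \log n}{\log n} = 2 . \]
\end{cor}

For spheres, the plane field problem is solved by the theorems quoted in Example~\ref{ex2}. Glover, Homer and Stong~\cite[Theorem 1.1]{ghs} treated real projective spaces. They also showed that $T$ has a \emph{complex} subbundle of complex rank $1 \le k \le n-1$ if and only if $n$ is odd and $k = 1$ or $n-1$. De Concini and Reichstein~\cite{dr} gave another proof of this, and classified the algebraic subbundles in every characteristic. Thus for $k \ge 2$ the fields in Theorem~\ref{thm.main}(b) are never complex subbundles. As far as we know, no field of $r$-planes on $\CP^n$ with $4 \le r \le n$ has been constructed before, and the real problem has remained open in this range.

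Part (a) of the theorem is proved in Sections~\ref{sect.int} and~\ref{sect.a}. We factor the characteristic classes of $T$ and impose integrality conditions on the factors. The use of spinor bundles for this purpose goes back to Mayer~\cite{mayer} and Atiyah~\cite{atiyah-vf}, and the series $x/\log(1+x)$ plays the role it has in the work of Atiyah and Todd~\cite{at}. Part (b) is proved in Sections~\ref{sect.obs} and~\ref{sect.b}. The obstruction we use is the one studied by Crabb~\cite{crabb} and Koschorke~\cite{koschorke}. We show that it vanishes by a relative, equivariant form of the power map argument of Adams~\cite{adams-j}; compare~\cite{aw} and~\cite{becker}. An arithmetic statement needed for this is proved in the appendix.

\section{Integrality conditions} \label{sect.int}

Put $N = n+1$, $h = c_1(H)$ and $x = e^h - 1$. The Chern character identifies $K(\CP^n)$ with the subring $\bbZ[x]/(x^N)$ of $\bbQ[h]/(h^N)$. We write $[h^i]f$ for the coefficient of $h^i$ in a series $f$, and similarly for other variables.

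In this section and the next, we assume that $T = E \oplus F$, where $E$ has real rank $2k$ and $2 \le 2k \le n$. Orient $E$ and $F$ compatibly with $T$. Their Euler classes are then $a h^k$ and $(N/a) h^{n-k}$, for some integer $a \neq 0$. Since $2k \le n$ and $p_k(E) = a^2 h^{2k}$, we can factor the total Pontryagin class as
\[ p(E) = \prod_{i=1}^k (1 + a_i^2 h^2), \qquad a_1 \cdots a_k = a , \]
where the $a_i$ are algebraic integers.

Recall that an oriented bundle $\xi$ of even rank, with $w_2(\xi) \equiv c h \pmod 2$, has a $\mathrm{spin}^c$ structure whose half-spin bundles, suitably labeled, satisfy
\begin{equation} \label{e.spin}
\ch(\Delta^+ - \Delta^-) = e^{c h/2} \, e(\xi) \, \hat{A}(\xi)^{-1} .
\end{equation}
Here $c$ is an integer and $e(\xi)$ is the Euler class.

\begin{lem} \label{lem.log}
Write $x/\log(1+x) = \sum g_i x^i$. For every prime $p$ we have $\nu_p(g_i) \ge -i/(p-1)$, with equality if $p-1$ divides $i$.
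\end{lem}

\begin{proof}
Substitute $x = \pi u$, where $\pi^{p-1} = p$. We have $\nu_p(i+1) \le i/(p-1)$, with equality only for $i = 0$ and $i = p-1$. Hence $\log(1+x)/x$ is a $p$-integral series in $u$, congruent to $1 \pm u^{p-1}$ modulo $\pi$. Now invert it.
\end{proof}

\begin{prop} \label{prop.todd}
For every prime $p$, we have $\nu_p(N) \ge \lfloor k/(p-1) \rfloor$.
\end{prop}

\begin{proof}
Choose $c$ with $w_2(E) \equiv ch$, so that $w_2(F) \equiv (N-c)h$. The classes~\eqref{e.spin} for $E$ and $F$ have the form $x^k f(x)$ and $x^{n-k} g(x)$, with $f, g \in \bbZ[x]$. Since $n - k \ge k$, the congruences
\begin{align*}
f(x) &\equiv a \, e^{c h/2} (h/x)^k \hat{A}(E)^{-1}, \\
g(x) &\equiv (N/a) \, e^{(N-c)h/2} (h/x)^{n-k} \hat{A}(F)^{-1}
\end{align*}
hold modulo $x^{k+1}$. As $\hat{A}(T)^{-1} = e^{-Nh/2} (x/h)^N$, we obtain the factorization
\[ f(x) g(x) \equiv \frac{N x}{\log(1+x)} \pmod{x^{k+1}} . \]
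Thus $N g_i \in \bbZ$ for $i \le k$, and Lemma~\ref{lem.log} applies.
\end{proof}

In particular, if $k \ge 2$, then $3 \cdot 2^k$ divides $N$. Consequently,
\begin{equation} \label{e.size}
\text{$n \ge 4k$ if $k \ge 2$, \quad and \quad $n \ge 8k$ if $k \ge 4$.}
\end{equation}

Regard the $a_i$ as elements of an algebraic closure of $\bbQ_2$, with valuation $\nu$ and valuation ring $\fo$. Put $b_i = a_i/2$. We locate these numbers by means of the Schwarzenberger conditions. This technique is applied to complex subbundles in~\cite[Section 3]{dr}, with archimedean estimates in place of $2$-adic ones.

\begin{prop} \label{prop.roots}
(a) If $k \ge 2$, then $E$ and $F$ are spin and every $b_i$ lies in $\fo$.

\smallskip
(b) If $k \ge 4$, then every $b_i$ is congruent to $0$ or $1$ modulo $2\fo$.
\end{prop}

\begin{proof}
The total Stiefel--Whitney classes of $E$ and $F$ are polynomials in $h$ over $\bbZ/2$, of degrees at most $k$ and $n-k$. Their product is thus equal to $(1+h)^N - h^N$ as a polynomial, and so it is prime to $1+h$. Let $w_{2j} = h^j$ be the highest non-zero class of $E$. Wu's formula gives $\mathrm{Sq}(w_{2j}) = w_{2j} \, w(E)$. Since $2j \le n$, this says that $w(E) = (1+h)^j$. Hence $j = 0$. As $N$ is even, both $E$ and $F$ are spin. Moreover, $p_i(E) \equiv w_{2i}(E)^2 = 0 \pmod 2$ for $i > 0$, so $\nu(a_i) > 0$ for all $i$.

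Write $E \otimes \bbC = \sum_j m_j H^j$ in $K(\CP^n)$, with $m_j \in \bbZ$. Comparing Chern characters, we see that
\[ \sum_{i=1}^k \bigl( q(a_i) + q(-a_i) \bigr) = \sum_j m_j \, q(j) \]
for every polynomial $q$ of degree at most $n$. Suppose $2kl \le n$, and apply this to the first $2k$ powers of $\binom{t}{l}$. Taking logarithms shows that
\[ \prod_{i=1}^k \Bigl( 1 - \tbinom{a_i}{l} u \Bigr) \Bigl( 1 - \tbinom{-a_i}{l} u \Bigr) \equiv \prod_j \Bigl( 1 - \tbinom{j}{l} u \Bigr)^{m_j} \pmod{u^{2k+1}} . \]
The left side has degree at most $2k$ and the right side lies in $\bbZ[[u]]$. Therefore each $\binom{a_i}{l}$ is an algebraic integer.

By~\eqref{e.size} we may take $l = 2$. Since $a_i - 1$ is a unit of $\fo$, we get $\nu(a_i) \ge 1$, which proves (a). If $k \ge 4$ we may take $l = 4$. This gives $\nu(b_i(b_i - 1)) \ge 1$, which proves (b).
\end{proof}

Let $\cD$ be the ring of series $\sum c_l h^l/l!$ with $c_l \in \fo$. It is closed under integration, and a series whose constant term is a unit is invertible in $\cD$.

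\begin{lem} \label{lem.D}
(a) If $\Phi \in \cD$ and $g \in t \, \fo[[t]]$, then $\Phi(2g) \in \Phi(0) + 2 \fo[[t]]$.

\smallskip
(b) For $b, b' \in \fo$, the following congruences hold modulo $2\cD$:
\begin{gather*}
\cosh(bh) \cosh(b'h) \equiv \cosh((b+b')h), \qquad \frac{\sinh(bh)}{bh} \equiv \frac{bh}{\sinh(bh)} \equiv \cosh(bh), \\
\frac{2h}{1 - e^{-h}} \equiv h + \cosh h - 1 .
\end{gather*}
\end{lem}

\begin{proof}
Part (a) holds because $\nu(2^l/l!) \ge 1$ for $l \ge 1$. Next, $\binom{i+j}{i}$ is even when $i$ and $j$ are odd, so $\sinh(bh)\sinh(b'h) \in 2\cD$. This gives the first congruence, and in particular $\cosh^2(bh) \equiv 1$. The congruence $\sinh(bh)/bh \equiv \cosh(bh)$ is seen term by term, and can now be inverted. The last congruence is the fact that $\nu(B_{2l}) = -1$ for $l \ge 1$, where $B_{2l}$ is the Bernoulli number.
\end{proof}

\section{Proof of Theorem~\ref{thm.main}(a)} \label{sect.a}

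We know from Example~\ref{ex2} that $r = 2k$. Proposition~\ref{prop.todd} settles the case $k = 1$, and shows in general that the odd part of $M_k$ divides $N$. It remains to estimate $\nu(N)$ for $k \ge 2$. Write $k = 2m + \kappa$, with $\kappa \in \{0, 1\}$, and put $b = b_1 \cdots b_k = a/2^k$.

Let $\Delta^{\pm}$ be the half-spin bundles of $F$. By multiplicativity, the Chern characters of $\Delta^+ - \Delta^-$ and $\Delta^+ + \Delta^-$ are the reductions modulo $h^N$ of the rational power series
\[ \delta(h) = \frac{N \, (2 \sinh(h/2))^N}{h \prod_i 2 \sinh(b_i h)} \qquad \text{and} \qquad \sigma(h) = \frac{(2 \cosh(h/2))^N}{2 \prod_i 2 \cosh(b_i h)} . \]

\begin{lem} \label{lem.two}
$\nu(N) \ge \nu(d_m) + 1 + \nu(b)$.
\end{lem}

\begin{proof}
Fix $j \in \{0, 1\}$ so that $j + \kappa + \sum b_i$ is a unit of $\fo$. For a power series $\Psi$, set
\[ I(\Psi) = \Res_{h=0} \; \Psi(h) \, \frac{e^{jh} (2 \sinh h)^{\kappa}}{(2 \sinh(h/2))^N} \, dh . \]
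This depends only on $\Psi$ modulo $h^N$. It is an integer if $\Psi \in \bbZ[x]$, because $(2 \sinh(h/2))^{-N} dh = (1+x)^{N/2 - 1} x^{-N} dx$. Since $\sigma + \delta$ reduces to $2 \ch \Delta^+$, we conclude that
\begin{equation} \label{e.even}
I(\sigma) + I(\delta) \in 2\bbZ .
\end{equation}

Let $\Phi \in \cD$ be a primitive of $e^{jh} (\sinh h)^{\kappa} / \prod \cosh(b_i h)$. The substitution $t = \tanh(h/2)$ gives
\[ I(\sigma) = 2^{-2m-1} \Res_{t=0} \, t^{-N} d\Phi = 2^{-2m-1} N \, [t^N] \, \Phi \bigl( 2(t + t^3/3 + t^5/5 + \cdots) \bigr) . \]
By Lemma~\ref{lem.D}(a), $\nu(I(\sigma)) \ge \nu(N) - 2m$. On the other hand,
\[ I(\delta) = \frac{N}{2^{2m} b} \; [h^{2m}] \; \cosh(jh) \Bigl( \frac{\sinh h}{h} \Bigr)^{\kappa} \prod_i \frac{b_i h}{\sinh(b_i h)} . \]
By Lemma~\ref{lem.D}(b), the series on the right is congruent modulo $2\cD$ to $\cosh((j + \kappa + \sum b_i)h)$. Its coefficient of $h^{2m}$ is thus a unit divided by $(2m)!$, and
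\[ \nu(I(\delta)) = \nu(N) - 2m - \nu((2m)!) - \nu(b) . \]
As $m \ge 1$, this is smaller than $\nu(I(\sigma))$. By~\eqref{e.even} it is at least $1$.
\end{proof}

The lemma finishes the proof unless $k \equiv 1 \pmod 4$. In that case $k \ge 5$, and we need one more factor of $2$. Since $\nu(b)$ is an integer, we may assume that $\nu(b) = 0$. Proposition~\ref{prop.roots}(b) then gives $b_i \equiv 1 \pmod{2\fo}$ for all $i$.

The rank $2(n-k)$ of $F$ is now congruent to $4$ modulo $8$, so $\Delta^+$ and $\Delta^-$ are quaternionic. If $V$ is a quaternionic bundle, then so are its Schur functors of degree $3$. Hence the Adams operation $\psi^3 V = S^3 V - S_{(2,1)} V + \Lambda^3 V$ is defined in $KSp$. As characters of $\mathrm{Spin}(2n-2k)$, we have $\Delta^+ \pm \Delta^- = \prod (z_i^{1/2} \pm z_i^{-1/2})$. It follows that
\begin{equation} \label{e.psi}
\psi^3 \Delta^+ = P \Delta^+ + Q \Delta^-, \qquad \text{where} \quad P \pm Q = \prod_i (z_i + z_i^{-1} \mp 1) .
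\end{equation}
Both $P$ and $Q$ are symmetric polynomials with integer coefficients in the $z_i + z_i^{-1}$, so they are virtual real representations. Thus~\eqref{e.psi} is an identity of virtual quaternionic representations. It therefore holds in $KSp(\CP^n)$, with $P, Q \in KO(\CP^n)$. Modulo $h^N$,
\[ \ch(P - Q) = \frac{\delta(3h)}{\delta(h)}, \qquad \ch(P+Q) = \rho(h) := \frac{\sigma(3h)}{\sigma(h)} . \]

We now pass from $\CP^n$ to $\CP^N$ by attaching a cell of dimension $2N \equiv 0 \pmod 8$. By Bott periodicity, $\pi_{2N-1}(BO) = \pi_{2N-1}(BSp) = 0$. The bundles $\Delta^{\pm}$ have rank in the stable range, so they extend to quaternionic bundles $D^{\pm}$ on $\CP^N$. Likewise $P$ and $Q$ extend to classes in $KO(\CP^N)$, which we denote by the same letters. By~\eqref{e.psi}, the class
\[ Z = \psi^3 D^+ - P D^+ - Q D^- \]
comes from $\widetilde{KSp}(S^{2N})$. The image of this group in $\widetilde{K}(S^{2N})$ has index $2$. Hence $\ch Z$ is an even multiple of $x^N$.

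Modulo $x^{N+1}$ we have
\begin{gather*}
\ch(D^+ - D^-) = \delta - \eps_1 x^N, \qquad \ch(D^+ + D^-) = \sigma - \eps_2 x^N, \\
\ch(P+Q) = \rho - \eps_3 x^N ,
\end{gather*}
where $\eps_1, \eps_2, \eps_3$ are congruent modulo $\bbZ$ to $[x^N]\delta$, $[x^N]\sigma$, $[x^N]\rho$, respectively. Now
\[ 2Z = \bigl( \psi^3 - (P-Q) \bigr)(D^+ - D^-) + \bigl( \psi^3 - (P+Q) \bigr)(D^+ + D^-) . \]
The series $\delta$, $\sigma$, $\delta(3h)/\delta(h)$ and $\rho$ have constant terms $0$, $2^{n-k}$, $3^{n-k}$ and $1$. Taking Chern characters, we find that
\begin{equation} \label{e.eps}
(3^N - 3^{n-k}) \eps_1 + (3^N - 1) \eps_2 - 2^{n-k} \eps_3 \in 4\bbZ .
\end{equation}

We claim that the second and third terms have valuation at least $2$. First,
\[ \sigma = 2^{n-k} (1 + x/2)^N (1+x)^{-N/2} \prod_i \cosh(b_i h)^{-1} . \]
By Lemma~\ref{lem.D}(a) with $t = x/2$, this lies in $2^{n-k} \fo[[x/2]]$, so $\nu(\eps_2) \ge -k-1$. Lemma~\ref{lem.two} gives $\nu(3^N - 1) = \nu(N) + 2 \ge k+3$, which takes care of the second term. Next,
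\[ \rho = (2 \cosh h - 1)^N \prod_i (2 \cosh(2 b_i h) - 1)^{-1} . \]
Here $2 \cosh h \in \bbZ[[x]]$, $\cosh(2 b_i h) \in \fo[[h]]$, and $h = \log(1+x) \in \fo[[x/\sqrt{2}]]$. Thus $\nu(\eps_3) \ge -N/2$. Since $n - k - N/2 \ge 2$, the claim follows.

As $\nu(3^N - 3^{n-k}) = \nu(3^{k+1} - 1) = 3$, we deduce from~\eqref{e.eps} that $\nu([x^N]\delta) \ge -1$. But
\[ [x^N]\delta = \Res \frac{\delta \, dx}{x^{N+1}} = \frac{N}{2^{k+1} b} \; [h^{k+1}] \; e^{-Nh/2} \, \frac{2h}{1 - e^{-h}} \prod_i \frac{b_i h}{\sinh(b_i h)} . \]
By Lemma~\ref{lem.D}(b), the series on the right is congruent modulo $2\cD$ to
\[ (h + \cosh h - 1) \cosh h \equiv h \cosh h + 1 - \cosh h . \]
Since $k+1$ is even, its coefficient of $h^{k+1}$ is a unit divided by $(k+1)!$. Since $m$ is even, $\nu((k+1)!) = \nu((2m)!) + 1$. Therefore
\[ -1 \le \nu([x^N]\delta) = \nu(N) - (k+1) - \nu((k+1)!) = \nu(N) - \nu(d_m) - 3 . \]
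So $\nu(N) \ge \nu(d_m) + 2$, as required.
\qed

\section{An obstruction class} \label{sect.obs}

We first recall the stable cohomotopy Euler class; see~\cite{crabb} or~\cite[Part II, Section 4]{cj}. Let $\xi$ be a real vector bundle over a finite complex $X$, and let $Y$ be a subcomplex. Denote by $\omega^i(X, Y; \xi)$ the group of fiberwise stable maps, trivial over $Y$, from $S^0$ to the $i$th suspension of the fiberwise one-point compactification of $\xi$. These groups have the usual exact sequences and Atiyah--Hirzebruch spectral sequence. They vanish for $i > \dim X - \rank \xi$. A section $s$ with no zeros on $Y$ defines a class $\gamma(\xi, s) \in \omega^0(X, Y; \xi)$, with the following properties.

\smallskip
(E1) It is natural, depends only on the homotopy class of the nowhere zero section $s|_Y$, and vanishes if $s|_Y$ extends to $X$ without zeros.

\smallskip
(E2) If $\eta$ is another bundle on $X$, with disc bundle $D\eta$ and sphere bundle $S\eta$, there is a suspension isomorphism
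\[ \omega^0(X, Y; \xi) \cong \omega^0(D\eta, \, S\eta \cup D\eta|_Y; \, \xi \oplus \eta) . \]
It sends $\gamma(\xi, s)$ to the class of the sum of $s$ and the tautological section of $\eta$.

\smallskip
(E3) If $Y$ is empty, $\dim X < 2 \rank \xi - 2$, and the class vanishes, then $\xi$ has a nowhere zero section.

\smallskip
Fix $k \ge 2$ and let $G = U(1) \times \{\pm 1\}$. In this section and the next, $H$ and $L$ denote the one-dimensional complex representations of $G$ given by the two projections. Put $\zeta = L H^2$. Its kernel $\Gamma$ is cyclic of order $4$, generated by $(i, -1)$. Let $S$ be the unit sphere in the sum of $k$ copies of $\zeta$, let $D$ be the unit disc in $L$, with coordinate $z$, and set
\[ B = S \times D, \qquad A = S \times \partial D . \]

Call a real representation $W$ of $G$ \emph{odd} if $(-1, 1)$ acts on it as $-1$. Such a $W$ is a sum of representations $H^j$ and $LH^j$ with $j$ odd. All stabilizers in $B$ lie in $\Gamma$, and every non-trivial subgroup of $\Gamma$ contains $(-1,1)$. Hence $G$ acts freely on $B \times S(W)$, where $S(W)$ is the unit sphere. The quotient $X_W$ is a compact manifold of dimension $2k - 1 + \dim W$, with boundary $(A \times S(W))/G$. Each representation of $G$ defines a vector bundle on $X_W$, which we denote by the same letter.

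A \emph{triple} $\tau = (W, W', \phi)$ consists of two odd representations and an isomorphism $\phi \colon A \times W \to A \times W'$ of real $G$-bundles over $A$. Triples can be added. We put $\tau^{-1} = (W', W, \phi^{-1})$ and $1_U = (U, U, \mathrm{id})$. The basic examples are
\[ \tau(j, d) = (H^j, \, LH^j, \, w \mapsto z^d w) \qquad \text{for odd $j, d \in \bbZ$.} \]
A triple has a class $[\tau] \in KO_G(B, A)$; see~\cite{segal}. It also defines a nowhere zero section $w \mapsto \phi(w)$ of $W'$ over $\partial X_W$, and hence a class
\[ \gamma(\tau) \in \omega^0(X_W, \partial X_W; W') . \]
For a prime $p$, we say that $\tau$ is \emph{$p$-trivial} if $\gamma(\tau)$ vanishes after localization at $p$.

\begin{prop} \label{prop.triple}
(a) If $[\tau] = 0$, then $\gamma(\tau \oplus 1_U) = 0$ for some odd $U$.

\smallskip
(b) If $\dim W > 2k$ and $\tau \oplus 1_U$ is $p$-trivial, then so is $\tau$.

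\smallskip
(c) Let $s > 0$ be prime to $2p$, and let $\eps = \pm 1$. Then $\tau \oplus \tau(j, d)^{\eps}$ is $p$-trivial if and only if $\tau \oplus \tau(sj, sd)^{\eps}$ is.
\end{prop}

\begin{proof}
(a) The vanishing of $[\tau]$ means that, for some representation $U$, the map $\phi \oplus \mathrm{id}_U$ extends to a $G$-isomorphism over $B$. The element $(-1, 1)$ acts trivially on $B$, so this extension preserves its eigenspaces. We may therefore replace $U$ by its odd part, and apply (E1).

\smallskip
(b) Decompose $S(W \oplus U)$ as the union of $S(W) \times D(U)$ and $D(W) \times S(U)$. Let $Y$ be the part of $X = X_{W \oplus U}$ coming from the second piece. With coefficients in $W' \oplus U$, we have an exact sequence
\[ \omega^{-1}(Y, Y \cap \partial X) \lra \omega^0(X, Y \cup \partial X) \lra \omega^0(X, \partial X) . \]
The first pair deformation retracts to $(X_U, \partial X_U)$, and
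\[ \dim X_U - \dim(W' \oplus U) = 2k - 1 - \dim W < -1 . \]
So the first group is zero, and the second map is injective. By excision and (E2), the middle group is $\omega^0(X_W, \partial X_W; W')$. Extend $\phi$ over $B$ as a linear $G$-map, not necessarily invertible. The section $(w, u) \mapsto (\phi(w), u)$ has no zeros on $Y \cup \partial X$. Its class in the middle group is $\gamma(\tau)$, and its class in the last group is $\gamma(\tau \oplus 1_U)$. This proves (b).

\smallskip
(c) Denote the two triples by $\tau_i = (W_i, W_i', \phi_i)$, for $i = 1, 2$. Define $f \colon W_1 \to W_2$ and $f' \colon W_1' \to W_2'$ to be the identity on the summand belonging to $\tau$, and $w \mapsto w^s/|w|^{s-1}$ on the remaining summand. These are norm-preserving $G$-maps of degree $s$, and $\phi_2 f = f' \phi_1$ over $A$. Hence
\[ f^* \gamma(\tau_2) = f'_* \gamma(\tau_1) \quad \text{in} \quad \omega^0(X_{W_1}, \partial X_{W_1}; W_2') . \]
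It suffices to show that $f'_*$ and $f^*$ are isomorphisms at $p$. All the bundles involved are orientable. The map $f'_*$ acts on the $E_2$-term of the Atiyah--Hirzebruch spectral sequence as multiplication by $s$, so it is an isomorphism at $p$. Next, $f \colon S(W_1) \to S(W_2)$ is an isomorphism on $\bbZ_{(p)}$-homology. Since the actions are free, the Serre spectral sequences over $BG$ show that the same is true of $X_{W_1} \to X_{W_2}$ and of $\partial X_{W_1} \to \partial X_{W_2}$. The Atiyah--Hirzebruch spectral sequence now gives the assertion for $f^*$.
\end{proof}

The following lemma connects these classes with plane fields.

\begin{lem} \label{lem.field}
Suppose $n \ge 4k$, and let $\tau_N$ be the sum of $N = n+1$ copies of $\tau(1,1)$. If $\gamma(\tau_N) = 0$, then $T$ has a real subbundle isomorphic to the sum $E$ of $k$ copies of the square of the hyperplane bundle.
\end{lem}

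\begin{proof}
We have $\tau_N = (V, LV, v \mapsto zv)$, where $V$ is the sum of $N$ copies of $H$. The quotient $S(V)/U(1)$ is $\CP^n$, and the representation $H$ gives the hyperplane bundle on it. Thus $(S \times S(V))/G$ is the real projective bundle $P(E)$. If $\lambda$ is its real Hopf line bundle, then $X_V$ is the disc bundle of $\lambda \otimes \bbC$ over $P(E)$.

By the Euler sequence, the bundle on $\CP^n$ defined by $V$ is $\bbC \oplus T$, where the trivial summand is spanned by the section $v$. Hence $LV = (\lambda \otimes \bbC) \oplus (\lambda \otimes T)$, and $zv$ is the tautological section of the first summand. By (E2), $\gamma(\tau_N)$ corresponds to the Euler class of $\lambda \otimes T$ over $P(E)$. Since $\dim P(E) = 2n + 2k - 1 < 4n - 2$, property (E3) gives a nowhere zero section of $\lambda \otimes T$. Such a section yields a fiberwise map $S(E) \to S(T)$ commuting with the antipodal maps.

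Haefliger and Hirsch~\cite{hh} proved that the inclusion of the space of linear isometries $\bbR^r \to \bbR^d$ in the space of odd maps $S^{r-1} \to S^{d-1}$ is $(2(d-r) - 1)$-connected. Here $d = 2n$, $r = 2k$, and the base has dimension $2n \le 2(d-r) - 1$. Our map can therefore be deformed to a linear embedding $E \to T$.
\end{proof}

\section{Proof of Theorem~\ref{thm.main}(b)} \label{sect.b}

The case $k = 1$ is Example~\ref{ex1}. Assume that $k \ge 2$, and put $m = \lfloor k/2 \rfloor$. We begin by finding relations among the classes $[\tau(j,d)]$. For odd $j$ and $d$, let $\chi(j) = (-1)^{(j-1)/2}$ and
\[ v(j, d) = \bigl( dj, \, dj^3, \dots, dj^{2m-1}; \; \chi(j) j, \, \chi(j) j^3, \dots, \chi(j) j^{2m-1} \bigr) \in \bbZ^{2m} . \]

\begin{lem} \label{lem.KO}
Suppose $\sum n_i \, v(j_i, d_i') = 0$ with $n_i \in \bbZ$, and let $y = \sum n_i \, [\tau(j_i, d_i')]$. Then $2y = 0$ in $KO_G(B, A)$. If $k \not\equiv 1 \pmod 4$, then $y = 0$.
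\end{lem}

\begin{proof}
By the Thom isomorphism and the exact sequence of a sphere~\cite{segal}, $K_G(B, A)$ is a free module of rank one over
\[ K_G(S) = \bbZ[H^{\pm 1}, L]/ \bigl( L^2 - 1, \, (1 - LH^2)^k \bigr) , \]
generated by the class $\beta$ of $(\bbC, L, z)$. Classes add when isomorphisms are composed. Hence, for any odd $d$, the complex triple $(H^j, LH^j, z^d)$ has class $H^j \bigl( \frac{d+1}{2} + \frac{d-1}{2} L \bigr) \beta$. The complexification of $\tau(j, d)$ is the sum of this triple and its conjugate $(H^{-j}, LH^{-j}, z^{-d})$. Its class is thus $f \beta$, where
\[ f|_{L = 1} = d(H^j - H^{-j}), \qquad f|_{L = -1} = H^j + H^{-j} . \]
The ring $K_G(S)$ is torsion free. It embeds in a product of four copies of $\bbC[h]/(h^k)$, by the substitutions $(L, H) = (1, \pm e^h)$ and $(-1, \pm i e^h)$. These send $f$ to $\pm 2d \sinh(jh)$ and $\pm 2i \chi(j) \sinh(jh)$. The hypothesis therefore says that the complexification of $y$ is zero. Passing back to the underlying real class, we get $2y = 0$.

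It remains to show that $KO_G(B, A)$ is torsion free if $k \not\equiv 1 \pmod 4$. The representations $4\zeta$ and $L \oplus 3\zeta$ have real dimension $8$. They are spin, because their determinants $\zeta^4$ and $H^6$ are squares. The real Thom isomorphism~\cite[Theorem 6.1]{atiyah-bott} gives, with compact supports,
\[ KO_G(B, A) = KO_G(S \times L) \cong KO_G(S \times (L \oplus 4\zeta)) \cong KO_G(S \times \zeta) . \]
On $S \times \zeta$ the group $\Gamma$ acts trivially, and $G/\Gamma$ acts freely with quotient $\CP^k$ minus a point. The group $\Gamma$ has three irreducible real representations, two of real type and one of complex type. They extend to $G$, as the trivial character, the real character $G \to \{\pm 1\}$, and $H$. Decomposing bundles into $\Gamma$-isotypic parts, we obtain
\[ KO_G(S \times \zeta) \cong \widetilde{KO}(\CP^k) \oplus \widetilde{KO}(\CP^k) \oplus \widetilde{K}(\CP^k) . \]
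This is torsion free for $k \not\equiv 1 \pmod 4$; see~\cite{fujii}.
\end{proof}

We also need the following fact, which is proved in the appendix.

\begin{prop} \label{prop.arith}
For every prime $p$, the vector $2 d_m \, v(1,1)$ is an integer combination of vectors $v(sj, sd) - v(j, d)$, where $j$ and $d$ are odd and $s > 0$ is prime to $2p$.
\end{prop}

Now suppose that $M_k$ divides $N = n+1$. Then $3 \cdot 2^k$ divides $N$, so $n \ge 4k$. By Lemma~\ref{lem.field}, it is enough to show that $\tau_N$ is $p$-trivial for every prime $p$.

Fix $p$. Recall that $M_k = 4d_m$ when $k \equiv 1 \pmod 4$. Proposition~\ref{prop.arith} and Lemma~\ref{lem.KO} therefore give, for every $k$, a relation $[\tau_N] = [\mu'] - [\mu]$, where
\[ \mu = \bigoplus_i \tau(j_i, d_i')^{\eps_i}, \qquad \mu' = \bigoplus_i \tau(s_i j_i, s_i d_i')^{\eps_i} , \]
each $\eps_i$ is $\pm 1$, and each $s_i > 0$ is prime to $2p$. By Proposition~\ref{prop.triple}(a), the triple $\tau_N \oplus \mu \oplus (\mu')^{-1} \oplus 1_U$ is $p$-trivial for some odd $U$. Applying Proposition~\ref{prop.triple}(c) to one summand of $(\mu')^{-1}$ at a time, we see that $\tau_N \oplus \mu \oplus \mu^{-1} \oplus 1_U$ is $p$-trivial.

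Write $\mu = (W, W', \phi)$. After a constant identification of $W' \oplus W$ with $W \oplus W'$, the isomorphism in $\mu \oplus \mu^{-1}$ becomes
\[ J(w, w') = (-\phi^{-1}(w'), \, \phi(w)) . \]
Since $J^2 = -1$, the path $\cos \theta + J \sin \theta$ joins $J$ to the identity through $G$-isomorphisms. By (E1), $\tau_N \oplus 1_{W \oplus W' \oplus U}$ is $p$-trivial. Finally $2N > 2k$, so Proposition~\ref{prop.triple}(b) shows that $\tau_N$ is $p$-trivial.
\qed

\section{Proof of Corollary~\ref{cor.main}}

(a) Diagonalizing a metric of signature $(r, 2n-r)$ with respect to a Riemannian metric splits $T$ into subbundles of ranks $r$ and $2n-r$. Conversely, a field of $r$-planes can be approximated by a smooth one. Changing the sign of a Riemannian metric on its orthogonal complement gives a metric of the required signature. Now apply Theorem~\ref{thm.main}.

\smallskip
(b) By the estimates of Chebyshev and Mertens,
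\[ \log M_k = \sum_{p \le k+1} \frac{k \log p}{p-1} + O(k) = k \log k + O(k) . \]
If $r(n) = 2k > 0$, then $M_k \le n+1$, and so $k \le (1 + o(1)) \log n / \log \log n$. On the other hand, $r(n) \ge 2k$ for $n = M_k - 1$ and $k \ge 2$, and for these $n$ we have $k \sim \log n / \log \log n$.
\qed

\section{Appendix: Proof of Proposition~\ref{prop.arith}}

Multiply vectors in $\bbZ^{2m}$ coordinatewise. Then $v(j,d) \, v(j',d') = v(jj', dd')$ and $v(1,1) = 1$, so the $v(j,d)$ span a subring $R$. Let $\fa$ be the ideal of $R$ generated by the elements $v(s,s) - 1$, with $s > 0$ prime to $2p$. We must show that $2d_m \in \fa$. It suffices to check this in $\fa_q = \fa \otimes \bbZ_q$ for each prime $q$. Note that $\fa_q$ is closed in $\bbZ_q^{2m}$, and that $R$ contains
\[ f_1 = v(1,1) - v(1,-1) = (2, \dots, 2; 0, \dots, 0) \quad \text{and} \quad f_2 = 2 - f_1 . \]

\smallskip
\emph{The case $q = 2$.} By continuity, $v(s,s) \equiv 1 \pmod{\fa_2}$ for every odd $s$. Let $\nabla g(t) = g(t+2) - g(t)$. For a polynomial $g$ of degree at most $2m$, Newton's formula reads
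\[ g(0) = \sum_{i=0}^{2m} \binom{-1/2}{i} (\nabla^i g)(1) . \]
The binomial coefficients have valuation $-i - \nu(i!) \ge -\nu(d_m)$. So there are $c_s \in \bbZ_2$, for $s = 1, 3, \dots, 4m+1$, such that $\sum c_s \, g(s) = d_m \, g(0)$ for all such $g$. In particular, $\sum c_s = d_m$ and $\sum c_s \, v(s,s) f_1 = 0$. Hence $d_m f_1 \in \fa_2$.

Since $\nabla^{2m}$ annihilates polynomials of degree less than $2m$, we also have
\[ \sum_{i=0}^{2m} \binom{2m}{i} v(2i+1, 2i+1) \, f_2 = 0 . \]
Hence $2^{2m} f_2 \in \fa_2$, and so $2 d_m = d_m (f_1 + f_2) \in \fa_2$.

\smallskip
\emph{The case where $q$ is odd.} The argument here is modeled on the treatment of Bernoulli numbers in~\cite{adams-j}. Letting $s$ tend to $1$ in $\bbZ_q$ through integers $s \equiv 3 \pmod 4$ prime to $p$, we see that $f_2 \in \fa_q$. Since $f_2/2$ is idempotent, it is enough to consider the first $m$ coordinates. There $R \otimes \bbZ_q$ projects onto the ring $R' \subset \bbZ_q^m$ spanned by the vectors $u(t) = (t, t^3, \dots, t^{2m-1})$, with $t \in \bbZ_q$. Let $\fb$ be the image of $\fa_q$. It contains $(s^{2l} - 1)_{l=1}^m$ for every unit $s \in \bbZ_q$. We will show that $d_m \in \fb$.

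For a power series $g(h)$, let $\hat{g}$ be the vector of its derivatives of orders $1, 3, \dots, 2m-1$ at $0$. If $g = e^{th}$, then $\hat{g} = u(t)$. Hence $\hat{g} \in R'$ whenever $g$ is congruent modulo $h^{2m}$ to an element of $\bbZ_q[x]$, where $x = e^h - 1$ as before. Take
\[ g(h) = \frac{1}{x} - \frac{1}{h} = \frac{1}{x} \Bigl( 1 - \frac{x}{\log(1+x)} \Bigr), \qquad \text{so that} \quad \hat{g} = \Bigl( \frac{B_{2l}}{2l} \Bigr)_{l=1}^m . \]
By Lemma~\ref{lem.log}, $d_m \hat{g} \in R'$. Let $s > 0$ be a primitive root modulo $q^2$. The series
\[ s \, g(sh) - g(h) = \frac{s}{(1+x)^s - 1} - \frac{1}{x} \]
lies in $\bbZ_q[[x]]$. Therefore $\theta = \bigl( (s^{2l} - 1) B_{2l}/2l \bigr)_{l=1}^m$ belongs to $R'$, and
\[ d_m \theta = (s^{2l} - 1)_{l=1}^m \cdot d_m \hat{g} \in \fb . \]

It remains to check that $\theta$ is invertible modulo $\fb$. Since $\bbZ_q^m$ is integral over $R'$, each maximal ideal of $R'$ consists of the vectors whose $l$th coordinate is divisible by $q$, for some $l$. If this ideal contains $\fb$, then $q-1$ divides $2l$. In that case $\nu_q(s^{2l} - 1) = 1 + \nu_q(2l)$, and $\nu_q(B_{2l}) = -1$ by von Staudt's theorem. So the $l$th coordinate of $\theta$ is a unit. Thus no maximal ideal contains both $\fb$ and $\theta$, and $d_m \in \fb$.
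\qed

\begin{thebibliography}{99}

\bibitem{adams} J. F. Adams, \emph{Vector fields on spheres}, Ann. of Math. (2) \textbf{75} (1962), 603--632.

\bibitem{adams-j} J. F. Adams, \emph{On the groups $J(X)$. I, II}, Topology \textbf{2} (1963), 181--195, and \textbf{3} (1965), 137--171.

\bibitem{aw} J. F. Adams and G. Walker, \emph{On complex Stiefel manifolds}, Proc. Cambridge Philos. Soc. \textbf{61} (1965), 81--103.

\bibitem{atiyah-bott} M. F. Atiyah, \emph{Bott periodicity and the index of elliptic operators}, Quart. J. Math. Oxford (2) \textbf{19} (1968), 113--140.

\bibitem{atiyah-vf} M. F. Atiyah, \emph{Vector fields on manifolds}, Arbeitsgemeinschaft f\"ur Forschung des Landes Nordrhein-Westfalen, Heft 200, Westdeutscher Verlag, 1970.

\bibitem{at} M. F. Atiyah and J. A. Todd, \emph{On complex Stiefel manifolds}, Proc. Cambridge Philos. Soc. \textbf{56} (1960), 342--353.

\bibitem{becker} J. C. Becker, \emph{The span of spherical space forms}, Amer. J. Math. \textbf{94} (1972), 991--1026.

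\bibitem{crabb} M. C. Crabb, \emph{$\bbZ/2$-homotopy theory}, London Math. Soc. Lecture Note Series 44, Cambridge University Press, 1980.

\bibitem{cj} M. C. Crabb and I. M. James, \emph{Fibrewise homotopy theory}, Springer, 1998.

\bibitem{dr} C. De Concini and Z. Reichstein, \emph{Nesting maps of Grassmannians}, Atti Accad. Naz. Lincei Rend. Lincei Mat. Appl. \textbf{15} (2004), 109--118.

\bibitem{fujii} M. Fujii, \emph{$K_O$-groups of projective spaces}, Osaka J. Math. \textbf{4} (1967), 141--149.

\bibitem{ghs} H. H. Glover, W. D. Homer and R. E. Stong, \emph{Splitting the tangent bundle of projective space}, Indiana Univ. Math. J. \textbf{31} (1982), 161--166.

\bibitem{hh} A. Haefliger and M. W. Hirsch, \emph{Immersions in the stable range}, Ann. of Math. (2) \textbf{75} (1962), 231--241.

\bibitem{koschorke} U. Koschorke, \emph{Vector fields and other vector bundle morphisms: a singularity approach}, Lecture Notes in Math. 847, Springer, 1981.

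\bibitem{mayer} K. H. Mayer, \emph{Elliptische Differentialoperatoren und Ganzzahligkeitss\"atze f\"ur charakteristische Zahlen}, Topology \textbf{4} (1965), 295--313.

\bibitem{segal} G. Segal, \emph{Equivariant $K$-theory}, Publ. Math. IH\'ES \textbf{34} (1968), 129--151.

\bibitem{steenrod} N. Steenrod, \emph{The topology of fibre bundles}, Princeton University Press, 1951.

\bibitem{thomas} E. Thomas, \emph{Vector fields on manifolds}, Bull. Amer. Math. Soc. \textbf{75} (1969), 643--683.

\end{thebibliography}

\end{document}
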